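\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\wh}{\widehat}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{Lem}[ThmA]{Lemma}
\newtheorem{Cor}[ThmA]{Corollary}
\newtheorem*{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}
\title{Goldbach numbers among polynomial values:\\
beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\phi\in\mathbb Z[x]$ have degree $k$ and positive leading coefficient.
We show that $2\phi(n)$ is a sum of two primes for all but
$N^{\beta_k+o(1)}$ integers $n\leq N$, where $\beta_k=k/15$ for
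$2\leq k\leq7$ and $\beta_k\leq1-15/(4k+15)$ in general. For degrees $2,3,4$
the known exponents $1/2,5/8,3/4$ become $2/15,1/5,4/15$. In degree one,
the exceptional set in Goldbach's problem has size at most $X^{2/15+o(1)}$.
The proof shows that every set of exceptions has large additive energy of
every order. It combines an estimate for bilinear sums having one short
variable with a sieve applied to each of the two summands.
\end{abstract}

\section{Introduction}

A Goldbach number is an even integer which is a sum of two primes. Let
$E(X)$ count the other even integers in $[1,X]$. Hardy and Littlewood
\cite{HL} deduced $E(X)\ll_\varepsilon X^{1/2+\varepsilon}$ from the
Generalized Riemann Hypothesis (GRH). Using the zero-free half-plane of
OpenAI \cite{OAI}, Pintz and Alth\"ofer \cite{PA} obtained the exponent
$7/12$, and Li and Liu \cite{LL} reached $1/2$.

For a fixed $\phi\in\mathbb Z[x]$ of degree $k$ with positive leading
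coefficient, write
\[
E_{k,\phi}(N)=\#\{1\leq n\leq N:\ 2\phi(n)\text{ is not a Goldbach number}\}.
\]
Perelli \cite{Per} saved an arbitrary power of $\log N$ over the trivial
bound, and Br\"udern, Kawada and Wooley \cite{BKW} saved $N^{c/k}$ with a
small absolute $c>0$. Perelli and Pintz \cite{PP} studied the case of
squares. The best earlier result known to us is due to Alth\"ofer, Chen,
Perelli and Pintz \cite{ACPP}. It states that
$E_{k,\phi}(N)\ll N^{\alpha_k+\varepsilon}$ with
\[
\alpha_2=\tfrac12,\qquad\alpha_3=\tfrac58,\qquad\alpha_4=\tfrac34,\qquad
\alpha_k=1-\frac1{k+1}\quad(k>4).
\]
We lower the exponent in every degree.

\begin{Thm}\label{th:1}
Let $\phi\in\mathbb Z[x]$ have degree $k\geq1$ and positive leading
coefficient. Then
$E_{k,\phi}(N)\ll_{\phi,\varepsilon}N^{\beta_k+\varepsilon}$ for every
$\varepsilon>0$, where $\beta_1=2/15$ and
\[
\beta_k=\begin{cases}
k/15&(2\leq k\leq7),\\
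(2k+15)/60&(8\leq k\leq17),\\
1-15/(4k+15)&(k\geq18).
\end{cases}
\]
In particular, $E(X)\ll_\varepsilon X^{2/15+\varepsilon}$.
\end{Thm}

Thus the exponent is below $1/2$ for all $k\leq7$, and for large $k$ the
saving is asymptotically $15/4$ times that of \cite{ACPP}. We do not obtain
a saving independent of $k$, except for $k$th powers of smooth numbers
(Section~\ref{sec:6}). Theorem~\ref{th:1} follows from a statement about
arbitrary sets.

\begin{Thm}\label{th:2}
Let $s\in\mathbb N$, $\varepsilon>0$ and $X\geq X_0(s,\varepsilon)$. Let
$\mathcal H\subset(X/2,X]$ be a set of $Z\geq1$ even integers, and put
$K(\alpha)=Z^{-1}\sum_{h\in\mathcal H}e(-h\alpha)$, where
$e(u)=e^{2\pi iu}$. If
\beq\label{eq:hyp}
\int_0^1|K(\alpha)|^{2s}\,d\alpha\leq X^{-2/15-\varepsilon},
\eeq
then $\mathcal H$ contains a Goldbach number.
\end{Thm}

The argument of \cite{ACPP}, based on the fourth moment in \cite{LL},
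amounts to this criterion with $1/2$ in place of $2/15$. We need only the
zero-free half-plane used there. A proof of GRH has since been announced
(see \cite{Ban}), but we do not use it.

The main step is Lemma~\ref{II}. It compares the dilates of a frequency by
a short factor, in the spirit of Matom\"aki, Radziwi\l\l\ and Tao
\cite{MRT}. The short factor is extracted as in Harman's sieve \cite{Har}
and by Ramar\'e's identity, as in \cite{MR}. Sieves with this kind of
information, and truncated M\"obius weights for them, were studied by Duke,
Friedlander and Iwaniec \cite{DFI} and by Ford and Maynard \cite{FM}. Our
weight is not a minorant of the primes, and we remove its excess by Chen's
switching principle \cite{Chen}. The use of exponential sums over the
exceptional set follows \cite{BKW,ACPP}.

In proving Theorem~\ref{th:2} we assume \eqref{eq:hyp} and, as we may,
$\varepsilon<1/100$. Put
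\[
\eta=\frac2{15},\quad\gamma=\frac{1+\eta}2=\frac{17}{30},\quad
z=X^\eta,\quad P=X^{1/400},\quad L=\log X,
\]
and $\mathcal I=(X/8,X]$. Constants may depend on $s$ and $\varepsilon$.
We write $A\lesssim B$ if $A\ll_\kappa X^\kappa B$ for every $\kappa>0$,
and $\tau$ is the divisor function. The major arcs $\mathfrak M$ consist of
the $\alpha\in\mathbb R/\mathbb Z$ with $\|\alpha-r/q\|\leq P/X$ for some
$q\leq P$ and $(r,q)=1$. Their complement is $\mm$. With
$\wh f(\alpha)=\sum_nf(n)e(n\alpha)$, we study
\beq\label{eq:R}
R(f,g):=\frac1Z\sum_{h\in\mathcal H}\sum_nf(n)g(h-n)
=\int_0^1\wh f(\alpha)\wh g(\alpha)K(\alpha)\,d\alpha.
\eeq
Let $\mathfrak S(h)=\sum_q\mu(q)^2c_q(h)/\varphi(q)^2$ be the usual singular
series, where $c_q$ is Ramanujan's sum. It is $\gg1$ for even $h$, so
\[
\mathcal M:=\frac1{ZL^2}\sum_{h\in\mathcal H}\mathfrak S(h)(h-X/4)\gg X/L^2.
\]
Our aim is $R(\varpi,\varpi)\gg\mathcal M$, where $\varpi$ is the indicator
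function of the primes in $\mathcal I$.

\section{Auxiliary results for sums over primes and almost primes}

The information about zeros comes from \cite{OAI}.

\begin{ThmA}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{ThmA}

Let $\chi$ have modulus at most $X$, and let $\delta_\chi$ be $1$ if $\chi$
is principal and $0$ otherwise. Perron's formula, with the contour moved to
real part $9/10$, gives in the standard way
\beq\label{eq:pnt}
\sum_{n\leq x}\Lambda(n)\chi(n)n^{-it}
=\delta_\chi\frac{x^{1-it}}{1-it}+O(x^{9/10}L^2)
\qquad(1\leq x\leq X,\ |t|\leq X^3).
\eeq
Let $\mu_v$ be the restriction of $\mu$ to the integers all of whose prime
factors are less than $v$. Call a sequence {\it admissible} if it is the
indicator function of the primes, or $\mu_v$ with $2\leq v\leq X$.

\begin{Lem}\label{cancel}
Let $a$ be admissible, let $\chi$ have modulus at most $X$, and let
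$|t|\leq X^2$. Suppose that $\chi$ is nonprincipal or that
$|t|\geq P^{1/2}$. Then, with $c_0=1/6000$, we have uniformly
\[
\sum_{m\leq x}a(m)\chi(m)m^{-it}\lesssim x^{1-c_0}\qquad(1\leq x\leq X).
\]
\end{Lem}

\begin{proof}
For $|t'-t|\leq X^{1/1000}$, \eqref{eq:pnt} and partial summation give
\beq\label{eq:primes}
\sum_{p\leq x}\chi(p)p^{-it'}\ll x^{999/1000}L^2.
\eeq
This settles the case of the primes. Now let
$1-c_0\leq\operatorname{Re}w\leq2$ and $|\operatorname{Im}w|\leq X^{1/1000}$.
Then $\sum_{p<v}\chi(p)p^{-w-it}\ll L^{1/2}$, by the trivial bound for
$p\leq L^{3000}$ and by \eqref{eq:primes} for larger $p$. Hence
$\prod_{p<v}(1-\chi(p)p^{-w-it})\lesssim1$. The result for $\mu_v$ follows
from Perron's formula with height $X^{1/1000}$, on moving the contour to
$\operatorname{Re}w=1-c_0$.
\end{proof}

Let $\mathcal R$ be the set of squarefree $n\in\mathcal I$ with no prime
factor below $z$. Write $n\in\mathcal R$ as $p_1\cdots p_j$, where $j\leq7$
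and $p_i=X^{x_i}$, and put $x_S=\sum_{i\in S}x_i$. A real function $f$
supported on $\mathcal R$ is {\it regular} if $f(n)=f_j(x_1,\ldots,x_j)$,
where $f_j$ is symmetric, independent of $X$, and determined by the
positions of the sums $x_S$ relative to finitely many fixed points of
$(0,1)$. Its {\it mean} is
\beq\label{eq:mean}
\overline f=f_1(1)+\sum_{j=2}^7\frac1{j!}\int_{\Sigma_j}
f_j(\mathbf x)\frac{dx_1\cdots dx_{j-1}}{x_1\cdots x_j},
\qquad\Sigma_j=\Bigl\{x_i\geq\eta,\ \sum x_i=1\Bigr\}.
\eeq
For example, $\varpi$ is regular and $\overline\varpi=1$.

\begin{Lem}\label{major}
If $f$ and $g$ are regular, then
$\int_{\mathfrak M}\wh f\,\wh g\,K=(\overline f\,\overline g+o(1))\mathcal M$.
\end{Lem}

\begin{proof}
Let $\alpha=r/q+\beta\in\mathfrak M$. Write $\wh f(\alpha)$ as a sum over
ordered tuples of primes, allowing repetitions at a cost $O(X/z)$. Replace
the primes one at a time by the measure $du/\log u$, together with a
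uniformly distributed reduced class modulo $q$.

When the other variables are fixed, the current one lies in $[z,V]$, where
$V$ is $X$ divided by their product. On each residue class the summand is
bounded and has variation $O(P)$. By \eqref{eq:pnt} the error is
$O(P^2L^2Vz^{-1/10})$. Since $\sum_{z\leq p\leq X}1/p\ll1$, and likewise for
the continuous measure, we obtain
\[
\wh f(\alpha)=\frac{\mu(q)}{\varphi(q)}v_f(\beta)+O(X^{74/75}P^2L^2),
\qquad v_f(\beta)=\frac1L\int_{\mathcal I}f^*(u)e(\beta u)\,du.
\]
Here $f^*(u)$ is \eqref{eq:mean} taken over $\sum x_i=(\log u)/L$, so that
$f^*(u)=\overline f+o(1)$ uniformly on $\mathcal I$. As $\mathfrak M$ has
measure $O(P^3/X)$, the error term contributes $o(X/L^2)$. Plancherel's
theorem and the bound $\int_{\mathcal I}e(\beta u)\,du\ll1/|\beta|$ give
\[
\int_{|\beta|\leq P/X}v_f(\beta)v_g(\beta)e(-h\beta)\,d\beta
=\frac{\overline f\,\overline g\,(h-X/4)+o(X)}{L^2}
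\qquad(h\in\mathcal H).
\]
Finally, $|c_q(h)|\leq(q,h)$ shows that the terms $q>P$ of
$\mathfrak S(h)$ contribute $\lesssim1/P$.
\end{proof}

For the minor arcs put
\[
U(\alpha)=|K(\alpha)|^{2s}=\sum_ju(j)e(j\alpha),\qquad
\|f\|_U^2=\int_\mm|\wh f(\alpha)|^2U(\alpha)\,d\alpha.
\]
This defines a seminorm, and $\|f\|_U^2\leq\sum|f(n)|^2$. The coefficients
$u(j)$ are nonnegative, have sum one and vanish for $|j|>sX$. Hypothesis
\eqref{eq:hyp} and the divisor bound give
\beq\label{eq:div}
u(0)\leq X^{-\eta-\varepsilon},\qquad
\sum_{q\leq Q}\sum_ju(qj)\lesssim Qu(0)+1.
\eeq
If $G(\alpha)=\sum g(l)e(l\alpha)$ is a nonnegative trigonometric
polynomial, $q\geq1$ and $Y\geq2$, then majorization by a Fej\'er kernel
yields
\beq\label{eq:fejer}
\int_{\|q\alpha\|\leq1/Y}G(\alpha)\,d\alpha\ll\frac1Y\sum_l|g(ql)|.
\eeq

The linear sums are handled by pruning, as in Br\"udern \cite{Bru}.

\begin{Lem}\label{I}
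Let $D=X^{\gamma+\varepsilon/4}$, $|b_d|\leq\tau(d)$ and
$f(n)=1_{\mathcal I}(n)\sum_{d\mid n,\,d\leq D}b_d$. Then
$\|f\|_U^2\lesssim X^{1-\varepsilon/2}+X/P$.
\end{Lem}

\begin{proof}
Let $\mathfrak N(Q)$ be the set of $\alpha$ with $\|q\alpha\|\leq Q/X$ for
some $q\leq Q$. Then $\mathfrak N(P)\subset\mathfrak M$. If $Q\leq X^{1/2}$
and $\alpha\notin\mathfrak N(Q)$, Dirichlet's theorem gives a reduced
fraction $r/q$ with $Q<q\leq X/Q$ and $|\alpha-r/q|\leq q^{-2}$. By
\cite[Lemma~2.2]{Vau},
\[
\wh f(\alpha)\lesssim\sum_{d\leq D}\min(X/d,\|d\alpha\|^{-1})\lesssim X/Q+D.
\]
By \eqref{eq:fejer} and \eqref{eq:div},
$\int_{\mathfrak N(2Q)}U\lesssim(Q/X)(Qu(0)+1)$. Sum over the sets
$\mathfrak N(2Q)\setminus\mathfrak N(Q)$ with $Q=2^iP\leq X^{1/2}$. These
cover $\mm$, again by Dirichlet's theorem. We obtain
$\|f\|_U^2\lesssim(D^2+X)u(0)+X/P$, as required.
\end{proof}

\begin{Lem}\label{II}
Fix $0<\sigma<\eta$. Let $a$ be admissible, let $J\subset[X^\sigma,z]$ be an
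interval, let $|b_n|\leq\tau(n)^2$, and put
\[
f(l)=1_{\mathcal I}(l)\sum_{mn=l,\ m\in J}a(m)b_n.
\]
Then $\|f\|_U^2\ll_\sigma X^{1-c}$, uniformly in $a$, $b$ and $J$, for some
$c=c(\sigma,\varepsilon)\in(0,\sigma)$.
\end{Lem}

\begin{proof}
Put $\delta=\min(\varepsilon/2,c_0\sigma/7)$ and $\Delta=X^\delta$. Split
$J$ into $O(\Delta^{1/3}L)$ intervals, each contained in some
$[M,(1+\Delta^{-1/3})M)$ with $X^\sigma\leq M\leq z$. On each of them
replace the condition $mn\in\mathcal I$ by $Mn\in\mathcal I$. This alters
$f$ at $O(X\Delta^{-1/3})$ integers, by $\lesssim1$ each. It therefore
suffices, with $c=\delta/4$, to prove $\|f\|_U^2\lesssim X/\Delta$ when
\[
\wh f(\alpha)=\sum_{M\leq m<2M}a_m\wh b(m\alpha).
\]
Here $a_m$ is the restriction of $a$ to an interval, and $b$ is now
supported on $(X/(8M),X/M]$.

\smallskip
{\it Step 1: dilation.} With $m$ running over all integers of $[M,2M)$, put
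\[
W(\beta)=\sum_m\frac1m\sum_{r=0}^{m-1}U\Bigl(\frac{\beta+r}m\Bigr)
=\sum_jw(j)e(j\beta),\qquad w(j)=\sum_mu(mj).
\]
This trigonometric polynomial is nonnegative and not identically zero, so it
is positive almost everywhere. For every measurable $G\geq0$ of period one,
\beq\label{eq:push}
\sum_m\int_0^1U(\alpha)G(m\alpha)\,d\alpha=\int_0^1W(\beta)G(\beta)\,d\beta.
\eeq
Cauchy's inequality gives, almost everywhere,
\[
|\wh f(\alpha)|^2\leq\Bigl(\sum_mW(m\alpha)\Bigr)
\sum_m\frac{|\wh b(m\alpha)|^2}{W(m\alpha)}.
\]
Let $\mathcal E$ be the set where $\sum_mW(m\alpha)\leq M/\Delta$. By
\eqref{eq:push} with $G=|\wh b|^2/W$,
\[
\int_{\mathcal E}|\wh f|^2U\leq\frac M\Delta\int_0^1|\wh b|^2
\lesssim\frac X\Delta.
\]

Put $Y=M/\Delta^2$, so that $Y\geq\Delta^2$. By \eqref{eq:div} we have
$w(0)\leq2X^{-\varepsilon}$ and $\sum_jw(j)\lesssim1$. If
$\alpha\notin\mathcal E$, then
\[
M/\Delta<\sum_mW(m\alpha)\leq\sum_jw(j)\min(2M,\|j\alpha\|^{-1}).
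\]
The term $j=0$ and the terms with $\|j\alpha\|>1/Y$ contribute
$o(M/\Delta)$. Hence
\[
1\leq4\Delta\sum_{j\neq0,\ \|j\alpha\|\leq1/Y}w(j)
\qquad(\alpha\notin\mathcal E).
\]
Multiply by $|\wh f|^2$ and integrate over $\mm\setminus\mathcal E$. Since
$U\leq1$, it remains to show, uniformly for $j\geq1$, that
\beq\label{eq:farey}
\int_{\alpha\in\mm,\ \|j\alpha\|\leq1/Y}|\wh f(\alpha)|^2\,d\alpha
\lesssim X/\Delta^2.
\eeq

\smallskip
{\it Step 2: passage to Dirichlet polynomials.} By \eqref{eq:fejer} the
integral in \eqref{eq:farey} is $\lesssim X(1+X/j)/Y$, which suffices if
$jY\geq X\Delta^2$. Otherwise $j\leq X$, and $T=X\Delta^3/(jY)$ satisfies
\beq\label{eq:T}
\Delta\leq T\leq X^2,\qquad jT=X\Delta^5/M.
\eeq
Every $\alpha$ in \eqref{eq:farey} has the form $r/q+\beta$ with $q\mid j$,
$(r,q)=1$ and $\beta\in\mathcal B_q$. Here $\mathcal B_q$ is defined by
$X|\beta|\leq T/\Delta^3$, with the further condition $X|\beta|>P$ if
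$q\leq P$. Similarly, define $\mathcal T_q$ by $|t|\leq T$, with the further
condition $|t|\geq P^{1/2}$ if $q\leq P$. For any $g\lesssim1$ supported on
$[X/8,2X]$ we claim that
\beq\label{eq:mellin}
\int_{\mathcal B_q}|\wh g(\beta)|^2d\beta\ll
\frac1X\int_{\mathcal T_q}|G(t)|^2dt+X^{-10},\qquad G(t)=\sum_lg(l)l^{-it}.
\eeq
Indeed, fix $\Psi\in C_c^\infty((0,\infty))$ equal to one on $[1/8,2]$.
Mellin inversion gives
\[
\wh g(\beta)=\frac1{2\pi}\int_{\mathbb R}G(t)
\int_0^\infty\Psi(x/X)e(\beta x)x^{it-1}\,dx\,dt.
\]
For $\beta\in\mathcal B_q$ and $t\notin\mathcal T_q$, repeated integration
by parts bounds the inner integral by $O_A((\Delta+|t|)^{-A})$ for every
$A$. The range $t\in\mathcal T_q$ gives the Fourier transform of
$(2\pi x)^{-1}\Psi(x/X)\int_{\mathcal T_q}G(t)x^{it}dt$. Plancherel's
theorem, first in $x$ and then in $\log x$, proves \eqref{eq:mellin}.

Write $m=d_1m_1$ and $n=d_2n_1$, where $(m_1n_1,q)=1$ and every prime factor
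of $d=d_1d_2$ divides $q$. By the divisor bound and Rankin's trick there
are $\lesssim1$ triples $(q,d_1,d_2)$, so we may fix one. Put $q_1=q/(q,d)$
and note that $q\leq q_1d$. Expand $e(rdm_1n_1/q)$ in characters modulo
$q_1$, use orthogonality in $r$, and apply \eqref{eq:mellin}. The
contribution of the triple to \eqref{eq:farey} is
\beq\label{eq:char}
\lesssim1+\frac q{Xq_1^2}\sum_{\chi\bmod q_1}|\mathfrak g(\chi)|^2
\int_{\mathcal T_q}|A(\chi,t)B(\chi,t)|^2dt,
\eeq
where $\mathfrak g(\chi)$ is the Gauss sum and
\[
A(\chi,t)=\sum_{(m_1,q)=1}\frac{a_{d_1m_1}\chi(m_1)}{m_1^{it}},\qquad
B(\chi,t)=\sum_{(n_1,q)=1}\frac{b_{d_2n_1}\chi(n_1)}{n_1^{it}}.
\]

\smallskip
{\it Step 3: mean values.} The mean value theorem
\cite[Theorem~6.4]{Mon} gives
\[
\sum_{\chi\bmod q_1}\int_{-T}^T|B(\chi,t)|^2dt
\lesssim\Bigl(q_1T+\frac X{Md_2}\Bigr)\frac X{Md_2}.
\]
For a single character the same holds with $T$ in place of $q_1T$.
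Trivially $A\ll M/d_1$.

Suppose first that $\chi$ is nonprincipal or that $q\leq P$. Then
$A\lesssim M^{1-c_0}$ on $\mathcal T_q$, by Lemma~\ref{cancel} for the
induced character modulo $q$. Here we use
$\mu_v(d_1m_1)=\mu_v(d_1)\mu_v(m_1)$; in the case of the primes, $A$ has at
most one term unless $d_1=1$. As $|\mathfrak g(\chi)|^2\leq q_1$, these
characters contribute to \eqref{eq:char}
\[
\lesssim\frac q{Xq_1}\,\frac{M^{2-c_0}}{d_1}
\Bigl(q_1T+\frac X{Md_2}\Bigr)\frac X{Md_2}\ll X\Delta^5M^{-c_0},
\]
by \eqref{eq:T} and $q\leq q_1d$. For the principal character with $q>P$ we
have $|\mathfrak g(\chi)|\leq1$, and the contribution is
\[
\lesssim\frac q{Xq_1^2}\,\frac{M^2}{d_1^2}
\Bigl(T+\frac X{Md_2}\Bigr)\frac X{Md_2}\ll\frac{X\Delta^5}q
\leq\frac{X\Delta^5}P.
\]
Since $\Delta^7\leq\min(M^{c_0},P)$, this proves \eqref{eq:farey}.
\end{proof}

\begin{Cor}\label{asym}
Let $f$ and $g$ be regular. Suppose that $f(n)=\sum_{d\mid n}\lambda_d$ for
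$n\in\mathcal R$, where $|\lambda_d|\leq1$ and $\lambda_d=0$ for
$d>X^\gamma$. Then
\[
R(f,g)=(\overline f\,\overline g+o(1))\mathcal M.
\]
\end{Cor}

\begin{proof}
H\"older's inequality and Parseval's identity give
\[
\int_\mm|\wh f\,\wh g\,K|\leq\|g\|_2\,\|f\|_2^{1-1/s}\,\|f\|_U^{1/s}.
\]
By \eqref{eq:R} and Lemma~\ref{major} it is enough to show that $f$ is
{\it negligible}, in the sense that $\|f\|_U^2\ll X^{1-c'}$ for some fixed
$c'>0$.

Let $\theta_v$ be the indicator function of the integers with no prime
factor below $v$, and put $\lambda'=\lambda\theta_z$. Apart from $O(X/z)$
integers which are not squarefree, $f$ agrees with
$1_{\mathcal I}(\lambda'*\theta_z)$. Take $\sigma=\varepsilon/4$, let
$c=c(\sigma/2,\varepsilon)$ be as in Lemma~\ref{II}, and put $y=X^{c/3}$.
Unless $l$ is divisible by the square of a prime $p\geq y$, we have
\[
\theta_z(l)=\theta_y(l)-\sum_{\substack{pn=l\\y\leq p<z}}
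\frac{\theta_y(n)}{1+\#\{p'\mid n:\ y\leq p'<z\}}.
\]
Convolve with $\lambda'$ and restrict to $\mathcal I$. The excluded $l$
affect only $O(X/y)$ values, and the sum over $p$ is negligible by
Lemma~\ref{II}.

It remains to treat $\theta_y(l)=\sum_{d\mid l}\mu_y(d)$ in the same way.
The terms $d\leq X^\sigma$ give a negligible function by Lemma~\ref{I}. A
squarefree $d>X^\sigma$ in this sum factors uniquely as $d=mpd'$, where
$p<y$, $m\leq X^\sigma<mp$, the prime factors of $m$ are below $p$, and
those of $d'$ lie in $(p,y)$. For each fixed $p$ we get a sum as in
Lemma~\ref{II}, with $a=\mu_p$ and
$J=(X^\sigma/p,X^\sigma]\subset[X^{\sigma/2},z]$. The total over $p$ has
squared seminorm $\ll y^2X^{1-c}=X^{1-c/3}$.
\end{proof}

\section{Auxiliary results for sieve weights}

Let $\psi$ be the indicator function of $[0,13/30]\cup(1/2,17/30]$, and let
$\nu(n)$ count the primes $p\leq X^{\gamma/2}$ dividing $n$. For
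$n\in\mathcal R$ put
\[
\rho(n)=\sum_{d\mid n}\mu(d)\psi\Bigl(\frac{\log d}L\Bigr),\qquad
\rho^+(n)=1-\nu(n)+\binom{\nu(n)}2.
\]
Put $\xi(n)=\max(\rho(n),0)$ for composite $n\in\mathcal R$. All three
functions are zero elsewhere. They are regular, and $\rho$ and $\rho^+$
have the form required of $f$ in Corollary~\ref{asym}.

\begin{Lem}\label{sieve}
We have $\rho-\xi\leq\varpi\leq\rho^+$ and
$\overline\rho-\overline{\rho^+}\,\overline\xi>0.005$.
\end{Lem}

\begin{proof}
Both $\rho$ and $\rho^+$ equal one at the primes of $\mathcal I$, and
$\rho^+=(\nu-1)(\nu-2)/2\geq0$ on $\mathcal R$. This gives the pointwise
inequalities.

Buchstab's function satisfies $0.56\leq\omega(u)\leq0.565$ for $u\geq3$
(see \cite{CG}). With all integrals taken over $[\eta,\gamma/2]$,
\[
\eta\,\overline{\rho^+}=\omega\Bigl(\frac1\eta\Bigr)
-\int\omega\Bigl(\frac{1-x}\eta\Bigr)\frac{dx}x
+\frac12\iint\omega\Bigl(\frac{1-x-x'}\eta\Bigr)\frac{dx\,dx'}{xx'}.
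\]
Every argument of $\omega$ is at least $13/4$. Hence
\[
\overline{\rho^+}\leq\tfrac{15}2\Bigl(0.565\bigl(1+\tfrac12\log^2\tfrac{17}8
\bigr)-0.56\log\tfrac{17}8\Bigr)<2.3.
\]
It follows that
$\overline\rho-\overline{\rho^+}\,\overline\xi\geq1-\sum_{j=2}^7C_j$, where
\[
C_j=\frac1{j!}\int_{\Sigma_j}\max(-\rho_j,1.3\rho_j)
\frac{dx_1\cdots dx_{j-1}}{x_1\cdots x_j},\qquad
\rho_j=\sum_S(-1)^{|S|}\psi(x_S).
\]
We ignore sets of measure zero. Since $\psi(x)+\psi(1-x)=1$ on $[0,1]$,
pairing $S$ with its complement gives $\rho_j=0$ on $\Sigma_j$ for even $j$,
and
\beq\label{eq:odd}
\rho_j=\sum_{|S|<j/2}(-1)^{|S|}(2\psi(x_S)-1)\qquad(j\text{ odd}).
\eeq
Trivially $C_7\leq1.3\cdot2^7\eta^{-7}15^{-6}/(7!\,6!)<10^{-5}$.

\smallskip
{\it Three factors.} At most one $x_i$ exceeds $13/30$, so \eqref{eq:odd}
gives $\rho_3=-2\psi(\max x_i)$. In the region $\max x_i\leq13/30$ use
$(x_1x_2x_3)^{-1}=\sum_{i<l}(x_ix_l)^{-1}$ and symmetry. With $r=4/17$ and
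$\operatorname{Li}_2(r)=\sum_{n\geq1}r^n/n^2$, its contribution to $C_3$ is
\begin{align*}
\int_4^{13}\log\frac{13}{17-u}\,\frac{du}u
&=\frac{\pi^2}6+\log^2(1-r)-2\log r\log(1-r)-2\operatorname{Li}_2(r)\\
&<0.44.
\end{align*}
The region $1/2<\max x_i\leq17/30$ contributes
\[
2\int_{13/30}^{1/2}\frac{\log(15x/2-1)}{x(1-x)}\,dx
\leq2\log\frac52\,\log\frac{17}{13}<0.492,
\]
by Chebyshev's integral inequality and the concavity of the logarithm. Thus
$C_3<0.932$.

\smallskip
{\it Five factors.} Write $x_i=2/15+y_i/3$. Let $\mathbb P$ and $\mathbb E$
refer to the uniform distribution on the simplex $y_i\geq0$, $\sum y_i=1$.
With $\Pi=(x_1\cdots x_5)^{-1}\geq5^5$,
\[
C_5=\frac{\mathbb E\bigl(\Pi\max(-\rho_5,1.3\rho_5)\bigr)}{5!\,4!\,3^4}.
\]
Let $b$ be the number of pairs $i<l$ with $\psi(x_i+x_l)=0$, that is, with
$y_i+y_l\in(0.5,0.7]\cup(0.9,1]$. Any two such pairs meet. Hence $b\leq4$,
and if $b=4$ the four pairs share an index. By \eqref{eq:odd},
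$\rho_5=6-2b$ unless some $y_i>0.9$, in which case $b=4$ and $\rho_5=0$.
Therefore
\[
\max(-\rho_5,1.3\rho_5)\leq7.8-\Gamma,\qquad
\Gamma:=2.6\,b-4.6\cdot1_{b=4}\geq0.
\]
From $\mathbb P(y_1+y_2>u)=(1-u)^3(1+3u)$ we get
\[
\mathbb Eb=10(0.3125-0.0837+0.0037)=2.325.
\]
The vector $(y_1+y_2,\ldots,y_1+y_5)$ has density at most $4!/3=8$, whence
\[
\mathbb P(b=4)\leq5\cdot8\cdot0.2^4+10\cdot0.0037=0.101.
\]
Thus $\mathbb E\Gamma\geq5.58$.

Next, $\sum x_i=1$ gives $\mathbb E\Pi=5\,\mathbb E(x_1x_2x_3x_4)^{-1}$.
Given $y_1$, the other $y_i$ form a uniform point of a fixed simplex
multiplied by $1-y_1$. So the conditional mean of $(x_2\cdots x_l)^{-1}$
increases with $y_1$, while $x_1^{-1}$ decreases. Chebyshev's inequality and
induction give $\mathbb E\Pi\leq5(\mathbb Ex_1^{-1})^4$. Since
\[
\mathbb Ex_1^{-1}=12\int_0^1\frac{(1-y)^3}{y+2/5}\,dy
=12\Bigl(\frac{343}{125}\log\frac72-\frac{449}{150}\Bigr)<\frac{16}3,
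\]
we have $\mathbb E\Pi<4046$. Consequently
\[
C_5\leq\frac{7.8\cdot4046-3125\cdot5.58}{233280}<0.061.
\]
Altogether $\sum C_j<0.995$.
\end{proof}

\section{Auxiliary results for sums over subsets of a polynomial sequence}

For $\mathcal A\subseteq\{1,\ldots,N\}$ with $Z$ elements, write
$F(\alpha)=\sum_{n\in\mathcal A}e(\phi(n)\alpha)$. We use two known
estimates. The first is a case of Wooley \cite[Theorem~1.1]{Woo}. The second
is due to Hughes and Wooley \cite[Theorem~4.1]{HW}.

\begin{ThmA}\label{wooley}
Let $\phi_1,\ldots,\phi_\ell\in\mathbb Z[x]$ be fixed, with
$\det(\phi_j^{(i)})_{1\leq i,j\leq\ell}$ not identically zero. Then
\[
\int_{[0,1]^\ell}\Bigl|\sum_{n\in\mathcal A}
e\Bigl(\sum_{j=1}^\ell\alpha_j\phi_j(n)\Bigr)\Bigr|^{\ell(\ell+1)}
d\boldsymbol\alpha\ll_\varepsilon N^\varepsilon Z^{\ell(\ell+1)/2}.
\]
\end{ThmA}

\begin{ThmA}\label{hw}
If $k\geq3$, then
$\int_0^1|F|^8\ll_{\phi,\varepsilon}N^{1+\varepsilon}Z^4$.
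\end{ThmA}

\begin{Cor}\label{moments}
The estimate
\beq\label{eq:moment}
\int_0^1|F(\alpha)|^{2s}\,d\alpha
\ll_{\phi,\varepsilon}N^{s-\ell+\varepsilon}Z^s
\eeq
holds for $(\ell,s)=(2,2)$ if $k\geq2$, for $(\ell,s)=(3,4)$ if $k\geq3$,
and for $s=\ell(\ell+1)/2$ if $1\leq\ell\leq k$.
\end{Cor}

\begin{proof}
The first and third cases extend Lemma~G and Corollary~E of \cite{ACPP}.
Let $k\geq2$, and let $r(l)$ count the solutions of $\phi(x)-\phi(y)=l$ in
$\mathcal A^2$. Then $r(0)\leq kZ$. For $l\neq0$ the difference $x-y$
divides $l$ and leaves fewer than $k$ choices for $y$, so
$r(l)\ll N^\varepsilon$. Hence $\sum r(l)^2\ll N^\varepsilon Z^2$, which is
the first case. The second case is Theorem~\ref{hw}.

For the third, apply Theorem~\ref{wooley} to $x,x^2,\ldots,x^{\ell-1},\phi$.
The determinant is a nonzero multiple of $\phi^{(\ell)}$. Classify the
solutions of $\sum_{i\leq s}(\phi(x_i)-\phi(y_i))=0$ by the values of
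$\sum_{i\leq s}(x_i^j-y_i^j)$ for $1\leq j<\ell$. There are
$O(N^{\ell(\ell-1)/2})=O(N^{s-\ell})$ classes. By orthogonality and the
triangle inequality, the size of each is at most the integral in
Theorem~\ref{wooley}.
\end{proof}

\section{Proof of Theorems 1 and 2}

Assume \eqref{eq:hyp}. The form $R$ is symmetric and bilinear, with
nonnegative coefficients, and $\varpi,\xi\geq0$. Lemma~\ref{sieve} and
Corollary~\ref{asym} give
\begin{align*}
R(\varpi,\varpi)&\geq R(\rho,\varpi)-R(\xi,\varpi)
\geq R(\rho,\varpi)-R(\rho^+,\xi)\\
&=\bigl(\overline\rho-\overline{\rho^+}\,\overline\xi+o(1)\bigr)\mathcal M>0
\end{align*}
for large $X$. Hence some $h\in\mathcal H$ is a sum of two primes. This
proves Theorem~\ref{th:2}.

For Theorem~\ref{th:1}, let $N$ be large. Then $\phi$ is increasing on
$(N/2,N]$, and the corresponding values of $2\phi$ lie in $O_\phi(1)$
intervals $(X/2,X]$ with $X\asymp_\phi N^k$. Fix one of these. Let
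$\mathcal A$ be the set of exceptional $n\in(N/2,N]$ whose values lie in
it, and suppose that $Z=\#\mathcal A\geq1$. The set
$\mathcal H=2\phi(\mathcal A)$ contains no Goldbach number, so
\eqref{eq:hyp} fails. For each pair $(\ell,s)$ in Corollary~\ref{moments}
we get
\[
X^{-2/15-\varepsilon}<Z^{-2s}\int_0^1|F|^{2s}
\ll N^{s-\ell+\varepsilon}Z^{-s}.
\]
After renaming $\varepsilon$, this reads
\beq\label{eq:Z}
Z\ll N^{1-(\ell-y)/s+\varepsilon},\qquad y=2k/15.
\eeq
The pair $(1,1)$ gives the exponent $2/15$ for $k=1$. The pairs $(2,2)$ and
$(3,4)$ give $k/15$ and $(2k+15)/60$. Finally, take
$\ell=\lceil2y\rceil\leq k$ and $s=\ell(\ell+1)/2$. Then
\[
2(\ell-y)(2y+1)-\ell(\ell+1)=(\ell-2y)(2y+1-\ell)\geq0,
\]
so $(\ell-y)/s\geq1/(2y+1)=15/(4k+15)$. Adding the bounds over the value
intervals and over dyadic ranges of $n$ completes the proof.
\hfill$\square$

\section{Further thin sequences}\label{sec:6}

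The Proposition in Section~5 of \cite{ACPP} can now be applied with the
exponent $\beta_k$. It shows that, for $a>0$, $r>1/(1-\beta_k)$ and almost
every $\beta\in[0,1]$, all but finitely many of the numbers
$2\lfloor a(n+\beta)^r\rfloor^k$ are Goldbach numbers. For $k=2$ the
condition $r>2$ is thereby relaxed to $r>15/13$, and for $k=3$ the condition
$r>8/3$ to $r>5/4$.

For monomials, Theorem~\ref{th:2} also gives an exponent independent of the
degree on a positive proportion of the indices.

\begin{Prop}
For every $k\geq2$ there is $\kappa>0$ with the following property. Among
the $n\leq N$ having no prime factor above $N^\kappa$, at most
$O_k(N^{3/4})$ are such that $2n^k$ is not a Goldbach number.
\end{Prop}

\begin{proof}
Take $s=\lceil k/2\rceil$ and $x=s/k\in[1/2,2/3]$. Vaughan's mean value
estimate (\cite{Vau89}; see also \cite[Chapter~12]{Vau}) bounds the number
of solutions of $\sum_{i\leq s}(x_i^k-y_i^k)=0$, in integers up to $N_1$
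with no prime factor above $N_1^{2\kappa}$, by
$O(N_1^{2s-k+k(1-1/k)^s+\varepsilon})$. Here $\kappa$ is sufficiently small
in terms of $k$ and $\varepsilon$.

Discard the $n\leq N^{3/4}$. Let $Z$ count the remaining exceptions with
$2n^k\in(X/2,X]$, and put $N_1=(X/2)^{1/k}$. If $Z\geq1$, then
$N^{3/4}\leq N_1\ll N$, and Theorem~\ref{th:2} gives
\[
Z^{2s}\ll N_1^{2s-k(13/15-e^{-x})+(k+1)\varepsilon}.
\]
The inequality $13/15-e^{-x}>x/2$ holds at $x=1/2$ and $x=2/3$, and between
them by concavity. For small $\varepsilon$ we obtain $Z\ll N_1^{3/4}$.
Summation over dyadic $X$ finishes the proof.
\end{proof}

\begin{rema}
For general $\phi$ and all $n$, we have not been able to prove
$E_{k,\phi}(N)\ll N^{1-c}$ with an absolute $c>0$, still less
$E_{k,\phi}(N)\ll N^\varepsilon$. By \eqref{eq:Z}, the exponent $2/15$ would
hold in every degree if \eqref{eq:moment} were true for $\ell=s=k$. That is
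the conjectured restriction estimate for polynomial sequences, which we can
use only for $k\leq2$.
\end{rema}

\end{document}
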